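\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\calP}{\mathcal P}
\newcommand{\calN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Arithmetic surfaces are coarsely dense]{Arithmetic surfaces are coarsely dense in the thick part of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

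\begin{abstract}
We prove that every closed hyperbolic surface with systole at least $\eps$ lies within bounded Teichm\"uller distance of a cover of the $(2,3,7)$ triangle orbifold, with a bound that does not depend on the genus. More precisely, the distance from any surface $X$ to the nearest such cover is $\frac12\log^+(1/\sys(X))$ up to a universal additive error. This answers a question of Fletcher, Kahn and Markovic positively for that orbifold. It also answers Mirzakhani's question on the coarse density of covers of a genus two surface, up to passing to a cover of degree at most $84$. The main tool is an existence theorem for exact solutions of sparse systems of equations, with no restriction on the number of equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M_g$ be the moduli space of closed oriented hyperbolic surfaces of genus $g\geq 2$. The Teichm\"uller distance on $\M_g$ is $\dist(X,Y)=\frac12\log K$, where $K$ is the least dilatation of a quasiconformal homeomorphism $X\to Y$. We write $\sys(X)$ for the length of a shortest closed geodesic in $X$, and call $X$ \emph{$\eps$-thick} if $\sys(X)\geq\eps$. The easiest way to produce thick surfaces of large genus is to take finite covers of a fixed compact surface or orbifold $S_0$. It is natural to ask whether, up to bounded distortion, all thick surfaces arise in this way.

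Counting gives no obstruction. Fletcher, Kahn and Markovic \cite{FKM} proved that the number of balls of a given radius needed to cover the $\eps$-thick part of $\M_g$ is $g^{2g}$ up to exponential factors, which is also the number of genus $g$ covers of a surface of genus $2$. They showed that the covers of $S_0$ do not become arbitrarily dense as $g$ grows. They also asked whether every surface of large injectivity radius is within a distance $d(S_0)$ of a cover of $S_0$, where $S_0$ is a closed surface or orbifold with $|\chi(S_0)|\leq 2$ \cite[Question 1.7]{FKM}.\footnote{A negative answer is recorded in \cite{FKM}, but the argument there lets $S_0$ degenerate. What it shows is that $d(S_0)$ cannot be chosen independently of $S_0$.} Mirzakhani asked whether the covers of a fixed surface of genus $2$ are coarsely dense in the thick part. Her question is listed as open by Fortier Bourque and Rafi \cite[Section 1]{FBR}, who also quote a theorem of D\'oria that the answer is negative for the Weil--Petersson metric. For the Teichm\"uller metric, the diameter estimate of Rafi and Tao \cite{RafiTao} bounds the distance to the nearest cover by a multiple of $\log g$.

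In this paper, we obtain a bound independent of the genus when $S_0$ is the $(2,3,7)$ triangle orbifold. Let $\Delta$ be its fundamental group, that is, the group of orientation-preserving symmetries of the tiling of $\HH$ by equilateral triangles with angles $2\pi/7$. Let $\A_g\subset\M_g$ be the finite set of surfaces $\HH/\Gamma$ where $\Gamma$ is a torsion-free subgroup of $\Delta$.

\begin{introthm}\label{thmA}
There is a universal constant $C$ such that for every $g\geq2$ and every $X\in\M_g$,
\[
\left|\,\dist(X,\A_g)-\frac12\log^+\frac1{\sys(X)}\,\right|\leq C .
\]
In particular, every $\eps$-thick surface is within a distance of $\A_g$ that depends only on $\eps$.
\end{introthm}

Here $\log^+t=\max(\log t,0)$. Thus a short geodesic is the only thing that can keep a surface far from $\A_g$. The surfaces in $\A_g$ are those glued from equilateral triangles with exactly seven at each vertex.

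Since all these surfaces cover the same orbifold, any two of them have a common cover of small degree. This has the following consequence.

\begin{introthm}\label{thmB}
For every $\eps>0$ there is a $K$ such that any two $\eps$-thick surfaces $X\in\M_g$ and $Y\in\M_h$ have unbranched covers, of degrees at most $84(h-1)$ and $84(g-1)$ respectively, that are $K$-quasiconformally homeomorphic.

In particular, for fixed $S\in\M_2$, every $\eps$-thick surface has a cover of degree at most $84$ which is within a distance $D(\eps,S)$ of a cover of $S$.
\end{introthm}

If $g-1$ and $h-1$ are coprime, then homeomorphic covers of $X$ and $Y$ have degrees at least $h-1$ and $g-1$, so the degrees in Theorem~\ref{thmB} are optimal up to the factor $84$. By comparison, the solution of the Ehrenpreis conjecture \cite{KM} gives covers with $K$ arbitrarily close to $1$ but of much larger degree. See \cite{Luo} for an effective version.

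Mirzakhani's question as she posed it asks for the second statement of Theorem~\ref{thmB} with $1$ in place of $84$. We do not prove this. Our argument requires that a certain set of local modifications have no conserved quantity (Lemma~\ref{lem:lattice}). For a torsion-free base, we expect the first homology to supply such quantities, and we do not know how to handle them.

\subsection*{Why study arithmetic surfaces?}

The group $\Delta$ is arithmetic \cite{Takeuchi}, hence so is every surface in $\A_g$. There are $g^{(2+o(1))g}$ arithmetic surfaces of genus $g$ \cite{BGLS}, which matches the covering number above as well as the growth of the Weil--Petersson volume of $\M_g$. This coincidence suggests that arithmetic surfaces are spread throughout moduli space, and D\'oria \cite{Doria} gave evidence for this by studying their systoles. Theorem~\ref{thmA} shows that a single commensurability class already comes within bounded distance of every point of the thick part. Any quantity that is controlled under quasiconformal maps, such as the systole or the first eigenvalue, can therefore be studied on subgroups of $\Delta$ at the cost of a bounded factor.

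\subsection*{Why is a global argument needed?}

It is well known that a thick surface has a triangulation with triangles of bounded shape and vertices of bounded degree (see \cite[Section 2]{FKM}). The difficulty is to make all the degrees equal. An isolated vertex of degree $6$ or $8$ among vertices of degree $7$ cannot be removed by retriangulating a disk around it, however large, because the hyperbolic structure defined by the triangles has non-trivial holonomy around that disk. If the surface has large injectivity radius, then every region of bounded size is contained in a disk. So the defects cannot be repaired one at a time, and we remove all of them at once.

\subsection*{Proof outline}

The proof of Theorem~\ref{thmA} has three main steps:
\begin{enumerate}
\item reducing the problem to a system of linear equations, one for each vertex of a decomposition of the surface into large polygons, whose unknowns are determined by how the polygons are subdivided;
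\item finding a random subdivision of a polygon for which these unknowns are uncorrelated and satisfy no linear relation or congruence;
\item showing that independent random subdivisions satisfy all the equations with positive probability.
\end{enumerate}

Step (1) uses three explicit triangulated disks. For subdivisions into triangles, the unknowns are twice the numbers of triangles at the corners of a polygon, which are the sequences studied by Conway and Coxeter \cite{CC}.

In step (3), each equation involves a large but bounded number of polygons, whereas the number of equations is proportional to the genus. The use of Fourier inversion to find exact solutions of linear systems follows Barvinok and Hartigan \cite{BH} and Kuperberg, Lovett and Peled \cite{KLP}. Those works prove local limit theorems, which require many more unknowns per equation than we have. We instead impose the equations one at a time, as in the proof of the Lov\'asz local lemma \cite{EL}, and control each stage by a cluster expansion of the kind used in statistical mechanics and field theory \cite{GJ}.

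\subsection*{Organization}

Sections \ref{sec:construction}, \ref{sec:fillings} and \ref{sec:equations} contain steps (1), (2) and (3) respectively. Section~\ref{sec:equations} involves no geometry and can be read on its own. We combine the three steps in Section~\ref{sec:thick} to treat thick surfaces, and deduce Theorems \ref{thmA} and \ref{thmB} in Section~\ref{sec:end}.

\section{The construction}\label{sec:construction}

In this section, we describe a class of cell decompositions that can be converted, with bounded distortion, into triangulations all of whose vertices have degree $7$.

\subsection{Maps}

A \emph{map} is a closed, connected, oriented surface obtained from finitely many polygons, its \emph{faces}, by gluing their sides in pairs. A face may be glued to itself and may have several corners at the same vertex. The \emph{degree} of a vertex is the number of corners at that vertex. We use this definition also for boundary vertices of a triangulated disk.

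Given a map $\D$, let $|\D|$ be the Riemann surface obtained by making each triangle of the barycentric subdivision of $\D$ a Euclidean equilateral triangle of side $1$. The dual map $\D^*$ has the same barycentric subdivision, so $|\D^*|=|\D|$.

\begin{lem}\label{lem:subdivide}
Suppose that $\D'$ is a subdivision of $\D$ and that each face of $\D$ contains at most $N$ corners of $\D'$. Then the distance between $|\D|$ and $|\D'|$ is bounded in terms of $N$.
\end{lem}
\begin{proof}
There are finitely many combinatorial types of subdivided polygons with at most $N$ corners. Each carries two piecewise Euclidean metrics, one from the polygon and one from its subdivision. For each type, fix a piecewise linear homeomorphism between the two which respects the sides of the polygon and has constant speed along each of them. These homeomorphisms agree along the edges of $\D$ and have bounded dilatation.
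\end{proof}

\begin{lem}\label{lem:seven}
If $\T$ is a triangulation of genus $g$ all of whose vertices have degree $7$, then $|\T|$ is within a universally bounded distance of a surface in $\A_g$.
\end{lem}
\begin{proof}
Replace each face of $\T$ by a hyperbolic equilateral triangle with angles $2\pi/7$, using one fixed bi-Lipschitz homeomorphism of constant speed on the sides. The total angle at each vertex is $2\pi$, so the result is a smooth hyperbolic surface. The triangulation lifts to the regular tiling of $\HH$, and the deck group preserves that tiling.
\end{proof}

\subsection{The tiles}

A \emph{patch} is a triangulated oriented disk whose interior vertices have degree $7$. Its \emph{boundary word} is the cyclic list of the degrees of its boundary vertices. We enlarge patches in two ways.
\begin{itemize}
\item \emph{Adding an ear} means gluing a triangle to a boundary edge. This replaces consecutive entries $(a,b)$ by $(a+1,1,b+1)$.
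\item \emph{Completing} a boundary vertex of degree $k\leq5$ means surrounding it with $7-k$ new triangles. This replaces $(a,k,b)$ by $(a+1,2,\ldots,2,b+1)$, with $6-k$ new entries equal to $2$.
\end{itemize}

We need three patches, called \emph{tiles}, each with distinguished boundary vertices called \emph{ports}. The tile $T_3$ is a single triangle, and its three vertices are ports. The tile $T_7$ is obtained from the wheel of seven triangles around a vertex by adding an ear to each boundary edge. Its boundary degrees alternate between $1$ and $4$, and its ports are the seven vertices of degree $1$.

To build the tile $T_{13}$, start with the same wheel and complete the underlined vertices in turn:
\begin{gather*}
(\underline2,2,2,2,2,2,2)\ \longrightarrow\ (3,2,2,2,2,\underline3,2,2,2,2)\ \longrightarrow\ (3,2,2,2,3,2,2,2,3,2,\underline2,2)\\
\longrightarrow\ (3,2,2,2,3,2,2,2,3,3,2,2,2,2,3).
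\end{gather*}
Call the boundary vertices of the last patch $x_1,\ldots,x_{15}$, in the order shown. Add an ear to every boundary edge except
\[
x_3x_4,\qquad x_4x_5,\qquad x_9x_{10},\qquad x_{15}x_1 .
\]
Then $x_3$ has degree $3$, $x_4$ has degree $2$, and every other $x_i$ has degree $4$. The ports of $T_{13}$ are $x_3$, $x_4$ and the eleven new vertices of degree $1$.

In each tile, the boundary vertices that are not ports have degree $4$. The ports cut the boundary of $T_k$ into $k$ arcs, which we call its \emph{sides}. The side $x_3x_4$ of $T_{13}$ is \emph{special}. The \emph{weight} of any other side is one more than its number of edges. Thus the sides of $T_3$ have weight $2$, those of $T_7$ have weight $3$, and the twelve ordinary sides of $T_{13}$ have weights between $2$ and $4$.

The gaps between tiles will be filled by \emph{strips}. The strip of length $n\geq1$ is a row of $2n$ triangles forming a parallelogram, with two long sides of $n$ edges and two short sides of one edge. The vertices in the interior of a long side have degree $3$. The endpoints of each short side have degrees $1$ and $2$, and these occur in the same order on both short sides as we go around the boundary. We allow both mirror images of the strip.

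\subsection{Balanced maps}

Consider a map whose faces are triangles, heptagons and $13$-gons, where each $13$-gon has one \emph{marked} corner. Match the corners of each $k$-gon with the sides of $T_k$, respecting the orientation and matching the marked corner with the special side. Each unmarked corner then inherits a weight.

A vertex is \emph{balanced} if it has exactly two marked corners, and the two sequences of unmarked corners between them have the same total weight. The map is \emph{balanced} if all its vertices are.

\begin{prop}\label{prop:balanced}
If $\D$ is a balanced map of genus $g$ with degrees at most $N$, then the distance from $|\D|$ to $\A_g$ is bounded in terms of $N$.
\end{prop}
\begin{proof}
Draw the appropriate tile inside each face, with each side of the tile facing the matching corner. Each port then faces an edge of $\D$. Across every edge of $\D$, join the two ports that face it by a new edge, called a \emph{bridge}.

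The complement of the tiles and bridges consists of one open disk around each vertex $v$ of $\D$. The boundary of this disk alternates between bridges and the sides that face the corners at $v$. It contains two special sides. The number of edges in either of the two remaining arcs is one more than the total weight of the sides in that arc. Since $v$ is balanced, the two arcs have the same number $n$ of edges.

Fill the disk with a strip of length $n$ whose short sides lie along the special sides. Choose the mirror image for which the vertices of degree $1$ land on the two copies of $x_3$, and those of degree $2$ on the two copies of $x_4$. This is possible at both ends at once because both special sides come from tiles with the same orientation.

We obtain a triangulation $\T$ of the surface, all of whose vertices belong to tiles. A boundary vertex of a tile is met once by a strip if it is not a port, and twice if it is a port, once on each side of its bridge. Its degree in $\T$ is therefore
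\[
4+3,\qquad 1+3+3,\qquad 3+1+3\qquad\text{or}\qquad 2+2+3,
\]
according to whether it is not a port, a port of degree $1$, a copy of $x_3$ or a copy of $x_4$. So every vertex of $\T$ has degree $7$.

Let $\D_1$ be obtained from $\D$ by joining the center of each face to its corners. The ports, sides and bridges form the dual map $\D_1^*$, and $\T$ is a subdivision of it. The number of corners per face in both subdivisions is bounded in terms of $N$, so the result follows from Lemmas \ref{lem:subdivide} and \ref{lem:seven}.
\end{proof}

\subsection{A surface of genus two}

We will need the following example to deal with small genera.

\begin{lem}\label{lem:nonempty}
The set $\A_g$ is non-empty for every $g\geq2$.
\end{lem}
\begin{proof}
Draw two disjoint triangles on a sphere and join their vertices by three disjoint bridges. Remove the three complementary quadrilaterals. Take two copies of the result, and join corresponding holes by annuli made of a cyclic row of eight triangles. This is a triangulated surface of genus $2$ in which each vertex has degree $1+3+3$. Its cyclic covers realize every genus.
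\end{proof}

\section{Polygons have random fillings with uncorrelated weights}\label{sec:fillings}

We will produce balanced maps by subdividing the faces of a map with large faces. In this section, we study the weights that can be obtained in a single face.

\subsection{Fillings}

A \emph{filling} of an oriented $d$-gon is a subdivision into triangles, heptagons and marked $13$-gons such that there is no new vertex on the boundary, no marked corner is at a boundary vertex, and every interior vertex is balanced. Its \emph{weight vector} $a\in\Z^d$ lists the total weight at each of the $d$ corners.

Any subdivision by diagonals into triangles and heptagons is a filling. The sum of the weights is $6d-12$ if there are only triangles, and $6d-21$ if there is exactly one heptagon.

We need one filling with an interior vertex. Arrange around a vertex $z$ a $13$-gon, then $k\geq1$ triangles, then another $13$-gon, then $k$ more triangles, with both marked corners at $z$. The vertex $z$ is balanced, so this is a filling of a $(2k+22)$-gon. Now let $d\geq27$, and let $j\in\{0,1,2,3\}$ have the parity of $d$. Cut $j$ triangles off the $d$-gon along diagonals, and fill the remaining $(d-j)$-gon as above. We call the result a \emph{rosette}. It has two properties that we will use.
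\begin{itemize}
\item Its weights are bounded independently of $d$, and all but a bounded number of them are equal to $4$.
\item The sum of its weights is $6j+4(d-j-22)$ plus a constant coming from the two $13$-gons. Hence this sum increases by $4$ when $j$ increases by $2$.
\end{itemize}

\subsection{The lattice of weights}

Let $e_1,\ldots,e_d$ be the standard basis of $\Z^d$.

\begin{lem}\label{lem:lattice}
For $d\geq27$, there is a finite set of fillings of the $d$-gon such that the differences of their weight vectors generate $\Z^d$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the group generated by all differences of weight vectors. It suffices to show that $\Lambda=\Z^d$.

Choose any five corners, index them cyclically by $\Z/5\Z$, and fix a triangulation of the complement of the pentagon that they span. Triangulating the pentagon by the two diagonals from the corner $i$ gives a weight vector
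\[
f_i=h+2(e_i-e_{i-1}-e_{i+1}),
\]
where $h$ does not depend on $i$. We have $f_i-f_{i+2}-f_{i-2}=2e_i-h$. Subtracting two of these identities shows that $2(e_i-e_j)\in\Lambda$. As the five corners were arbitrary, $\Lambda$ contains every vector with even entries and sum zero.

Next, given distinct corners $i$ and $j$, choose six other corners. Consider the heptagon spanned by these six and $i$, and the one spanned by these six and $j$. Complete each to a filling using triangles. The difference of the two weight vectors has sum zero and is odd exactly at $i$ and $j$. Hence $e_i-e_j\in\Lambda$, so $\Lambda$ contains every vector with sum zero.

Finally, the previous subsection shows that $\Lambda$ contains vectors with sums $9$ and $4$, and these numbers are coprime.
\end{proof}

\subsection{Cancelling the correlations}

Call a finitely supported probability measure on $\Z^k$ \emph{good} if its coordinates are pairwise uncorrelated and the differences of the points in its support generate $\Z^k$.

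\begin{prop}\label{prop:random}
There is an integer $m\geq48$ such that for every $d\geq m$, the $d$-gon has a random filling, taking finitely many values, whose weight vector has a good law and whose weights all have the same mean $\mu_d\in[3,5]$.
\end{prop}
\begin{proof}
In this proof, $d$ is large and $C$ denotes constants independent of $d$. Index the corners by $\Z/d\Z$. For a filling with weight vector $a$, set
\[
b_i=a_i-4,\qquad \bar b=\frac1d\sum_i b_i,\qquad A_\ell=\frac1d\sum_i b_ib_{i+\ell}\quad(1\leq\ell\leq d/2).
\]
If we turn a random filling by an independent uniformly random rotation, then the mean of each $b_i$ becomes $\beta=\E\,\bar b$, and the mean of each $b_ib_{i+\ell}$ becomes $\E A_\ell$. To make the weights uncorrelated, it is thus enough to arrange that $\E A_\ell=\beta^2$ for every $\ell$. We do this by mixing three kinds of fillings.

The random filling $G$ gives positive probability to each filling from Lemma~\ref{lem:lattice}, but is a fixed rosette with probability so close to $1$ that $\E\big(\sum_i|b_i|\big)^2\leq C$. It satisfies
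\begin{equation}\label{eq:G}
|\E\,\bar b|\leq C/d\qquad\text{and}\qquad\sum_\ell|\E A_\ell|\leq C/d .
\end{equation}

The filling $F_0$ is the triangulation by all the diagonals from the corner $0$. It has $b_0=2d-8$, $b_{\pm1}=-2$, and $b_i=0$ otherwise. Hence
\begin{equation}\label{eq:F0}
A_\ell\leq C/d\ \text{ for all }\ell\qquad\text{and}\qquad\sum_\ell|A_\ell|\leq C .
\end{equation}

For $1\leq k\leq d/2$, the random filling $F_k$ is defined as follows. Choose an integer $j$ uniformly in $[0.6d,0.9d]$ and draw the diagonal from $0$ to $j$. Triangulate the polygon $0,1,\ldots,j$ by the diagonals from $k$, and the other polygon by the diagonals from $0$. Then
\[
d\leq b_k\leq2d,\qquad d/10\leq b_0\leq d,\qquad b_j=2,
\]
at most three other entries are equal to $-2$, and the rest vanish. The product $b_0b_k$ occurs only in $A_k$. There are boundedly many other non-zero products of two distinct entries, each of absolute value at most $4d$. Among them, only $b_jb_0$ and $b_jb_k$ are larger than $4$, and these occur in a given $A_\ell$ for at most four values of $j$. Therefore $F_k$ satisfies
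\begin{equation}\label{eq:Fk}
\lambda_k:=\E A_k\geq d/20,\qquad \E A_\ell\leq C/d\ \text{ for }\ell\neq k,\qquad\sum_{\ell\neq k}|\E A_\ell|\leq C .
\end{equation}

Let $p=d^{-1/4}$, and let $Q$ be the simplex of vectors $q=(q_k)_{1\leq k\leq d/2}$ with non-negative entries and sum at most $p$. Given $q\in Q$, use $G$ with probability $1-p$, use $F_k$ with probability $q_k$, and use $F_0$ with the remaining probability. Every triangulation by diagonals has $\bar b=2-12/d$. Thus the number $\beta$ for this mixture does not depend on $q$, and $\beta=2p+O(1/d)$. By \eqref{eq:G}, \eqref{eq:F0} and \eqref{eq:Fk}, the mixture satisfies
\[
\E A_\ell=\lambda_\ell q_\ell+r_\ell(q),\qquad\text{where}\quad r_\ell(q)\leq C/d\quad\text{and}\quad\sum_\ell|r_\ell(q)|\leq C,
\]
for some affine functions $r_\ell$ on $Q$.

Define $\Phi(q)_\ell=(\beta^2-r_\ell(q))/\lambda_\ell$. These numbers are positive because $\beta^2$ is asymptotic to $4d^{-1/2}$. Their sum is at most
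\[
\frac{20}{d}\left(\frac d2\,\beta^2+C\right)=O(d^{-1/2}),
\]
which is less than $p$. So $\Phi$ maps $Q$ to itself, and has a fixed point by Brouwer's theorem. At the fixed point, $\E A_\ell=\beta^2$ for every $\ell$.

After a random rotation, the weights of this mixture are uncorrelated and have mean $4+\beta\in[3,5]$. Each filling from Lemma~\ref{lem:lattice} still has positive probability, so the law is good.
\end{proof}

\section{Sparse systems of equations have exact solutions}\label{sec:equations}

In this section, we show that a sum of independent vectors with good laws takes every value near its mean, provided that each coordinate receives enough contributions. It is essential that $R_0$ below does not depend on the number of coordinates.

\begin{thm}\label{thm:equations}
Let $\calN$ be a finite set of good measures and let $B\geq1$. There is an $R_0$ such that the following holds for every $R\geq R_0$.

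Let $V$ be a finite set and let $(V_P)$ be a finite family of subsets of $V$ such that each $v\in V$ belongs to at least $R$ and at most $BR$ of them. Let $Y_P\in\Z^{V_P}\subset\Z^V$ be independent random vectors whose laws belong to $\calN$, for some orderings of the sets $V_P$, and let $Y=\sum_PY_P$. Then $\mathbb P(Y=c)>0$ for every $c\in\Z^V$ with
\[
\|c-\E Y\|_\infty\leq B\sqrt R .
\]
\end{thm}

Throughout the section, the positive constants $C$, $\kappa$ and $\delta$ depend only on $\calN$ and $B$.

\subsection{Fourier estimates}

For $\theta\in[-\pi,\pi]^V$ and $A\subset V$, let $\theta_A$ be obtained from $\theta$ by setting the coordinates outside $A$ to zero. We also use the rescaled variable $x=\sqrt R\,\theta$. For $A\subset V_P$, let
\[
\phi_P^A(\theta)=\E\exp\big(i\langle\theta_A,Y_P-\E Y_P\rangle\big).
\]
For disjoint non-empty sets $A,A'\subset V_P$, let
\[
D_P^{A,A'}=\phi_P^{A\cup A'}-\phi_P^A\,\phi_P^{A'} .
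\]

\begin{lem}\label{lem:fourier}
We have $|\phi_P^A(\theta)|\leq e^{-\kappa|\theta_A|^2}$ and
\[
|D_P^{A,A'}(\theta)|\leq CR^{-3/2}\,e^{-\kappa|\theta_{A\cup A'}|^2}\sum_{u\in A}(1+x_u^2)\prod_{w\in A'}(1+x_w^2).
\]
\end{lem}
\begin{proof}
If $|\phi_P^A(\theta)|=1$, then $\langle\theta_A,y-y'\rangle\in2\pi\Z$ for all $y,y'$ in the support of $Y_P$. These differences generate $\Z^{V_P}$, so $\theta_A=0$. For the same reason, the covariance matrix of $Y_P$ is positive definite. The first inequality follows by Taylor expansion near the origin and by compactness away from it.

The function $D=D_P^{A,A'}$ vanishes when $\theta_A=0$ or $\theta_{A'}=0$, so
\[
D(\theta)=\int_0^1\!\!\int_0^1\sum_{u\in A,\,w\in A'}\theta_u\theta_w\,(\partial_u\partial_wD)(s\theta_A+t\theta_{A'})\,ds\,dt .
\]
Each $\partial_u\partial_wD$ vanishes at the origin because the coordinates of $Y_P$ are uncorrelated. Choosing $u\in A$ and $w\in A'$ for which $|\theta_u|$ and $|\theta_w|$ are largest, we get
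\[
|D(\theta)|\leq C|\theta_u||\theta_w|\big(|\theta_u|+|\theta_w|\big)\leq CR^{-3/2}(1+x_u^2)(1+x_w^2).
\]
The exponential factor in the statement is bounded below, so it can be inserted after increasing $C$.
\end{proof}

For $U\subset V$, let $Z(U)$ be the probability that $Y(v)=c(v)$ for all $v\in U$, with $Z(\varnothing)=1$. Writing $\beta=c-\E Y$, Fourier inversion gives
\begin{equation}\label{eq:inversion}
Z(U)=\frac1{(2\pi)^{|U|}}\int_{[-\pi,\pi]^U}\ \prod_{v\in U}e^{-i\beta_v\theta_v}\prod_P\phi_P^{V_P\cap U}(\theta)\,d\theta .
\end{equation}
The case of one equation is the classical local limit theorem.

\begin{lem}\label{lem:one}
If $R$ is large enough, then $Z(\{v\})\geq2\delta/\sqrt R$ for every $v\in V$.
\end{lem}
\begin{proof}
The number $s=\Var(Y(v))/R$ lies between two positive constants. As a function of $x=x_v$, the integrand in \eqref{eq:inversion} is bounded by $e^{-\kappa x^2}$ in absolute value. On any bounded interval, Taylor expansion shows that it is equal to $\exp(-i\beta_vx/\sqrt R-sx^2/2)+O(R^{-1/2})$. Hence
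\[
\sqrt R\,Z(\{v\})=\frac{1}{\sqrt{2\pi s}}\exp\left(-\frac{\beta_v^2}{2sR}\right)+o(1)
\]
uniformly as $R\to\infty$. The main term is bounded below since $\beta_v^2\leq B^2R$.
\end{proof}

\subsection{Adding one equation at a time}

We now show that the probability of one equation remains of order at least $1/\sqrt R$ after conditioning on any set of other equations.

\begin{proof}[Proof of Theorem~\ref{thm:equations}]
We prove by induction on $|U|$ that
\begin{equation}\label{eq:claim}
Z(U)\geq\frac{\delta}{\sqrt R}\,Z(U\setminus\{v\})\qquad\text{for all }v\in U .
\end{equation}
This implies that $Z(V)>0$. Fix $U$ and $v\in U$, and assume \eqref{eq:claim} for all smaller sets.

The \textbf{first step} is to expand the integrand of \eqref{eq:inversion} by a branching procedure. Each term of the expansion comes with a set $W\subset U$, its \emph{cluster}. We start with the whole integrand and $W=\{v\}$. Suppose that a term has a factor $\phi_P^E$ for which both $A=E\cap W$ and $A'=E\setminus W$ are non-empty. Take the first such factor, in some fixed order, and replace the term by the sum of two terms:
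\begin{itemize}
\item in the first, $\phi_P^E$ is replaced by the two factors $\phi_P^A\phi_P^{A'}$ and the cluster is unchanged;
\item in the second, $\phi_P^E$ is replaced by $D_P^{A,A'}$, the set $A'$ is added to the cluster, and we \emph{record} the pair $(P,A')$.
\end{itemize}
At every stage, the sets of variables of the factors with index $P$ form a partition of $V_P\cap U$. Moreover, the elements of $V_P\cap U$ outside the cluster all belong to a single factor, of the form $\phi_P^E$. Each step refines one of the partitions or enlarges the cluster, so the procedure terminates.

In a final term $\sigma$ with cluster $W_\sigma$, no factor involves both $W_\sigma$ and its complement. The factors outside $W_\sigma$ are exactly those of the integrand for $Z(U\setminus W_\sigma)$. Hence
\begin{equation}\label{eq:expansion}
Z(U)=\sum_\sigma I_\sigma\,Z(U\setminus W_\sigma),
\end{equation}
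where $I_\sigma$ is the normalized integral of the remaining factors over $[-\pi,\pi]^{W_\sigma}$.

A final term is determined by its set of records. Indeed, two different final terms part ways at a step where one of them records some new pair $(P,A')$ and the other does not. From then on, the other can only record pairs $(P,A'')$ with $A''$ a proper subset of $A'$.

The term with no records contributes $Z(\{v\})Z(U\setminus\{v\})$ to \eqref{eq:expansion}. For the others, the induction hypothesis gives
\[
Z(U\setminus W_\sigma)\leq(\sqrt R/\delta)^{|W_\sigma|-1}Z(U\setminus\{v\}).
\]
By Lemma~\ref{lem:one}, inequality \eqref{eq:claim} will follow once we show that
\begin{equation}\label{eq:goal}
\sum_{\sigma\,:\,W_\sigma\neq\{v\}}(\sqrt R/\delta)^{|W_\sigma|}\,|I_\sigma|\leq1 .
\end{equation}

The \textbf{second step} is to bound this sum by a sum over trees. Apply Lemma~\ref{lem:fourier} to each factor of $I_\sigma$. Every $w\in W_\sigma$ occurs in at least $R$ factors, so the exponentials contribute at most $e^{-\kappa x_w^2}$ for each $w$. Every $w\in W_\sigma\setminus\{v\}$ belongs to exactly one recorded set $A'$, which contributes one factor $1+x_w^2$. Expanding the sums over $u\in A$ amounts to choosing, for each record $(P,A')$, a \emph{parent} $u\in V_P$ that joined the cluster before $A'$ did. Let
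\[
d\rho(x)=\delta^{-1}(1+x^2)e^{-\kappa x^2}dx\qquad\text{and}\qquad M=\int_\R d\rho .
\]
Changing variables from $\theta$ to $x$, we obtain
\begin{equation}\label{eq:tree}
(\sqrt R/\delta)^{|W_\sigma|}\,|I_\sigma|\leq\sum_{\text{parents}}\ \prod_{w\in W_\sigma}\int_\R\big(CR^{-3/2}(1+x^2)\big)^{n_w}d\rho(x),
\end{equation}
where $n_w$ is the number of records with parent $w$.

Define a finite \emph{tree with root $u\in V$} recursively as follows. It consists of a possibly empty set of \emph{branches} $(P,A')$, with $u\in V_P$ and $\varnothing\neq A'\subset V_P$, together with a tree with root $w$ for each branch and each $w\in A'$. The same element of $V$ may label several nodes. The \emph{value} of a tree is the product over its nodes of the integral in \eqref{eq:tree}, with $n_w$ the number of branches at the node.

A final term together with a choice of parents defines a tree with root $v$, and can be recovered from that tree. So the left-hand side of \eqref{eq:goal} is at most the total value of the trees with root $v$ that have at least one branch.

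The \textbf{last step} is to sum over trees. The tree without branches has value $M$. We claim that for every $n$ and every root, the trees of depth at most $n$ have total value at most $M+1$. This is true for $n=0$. Assume it for $n$, and let $k$ be the largest dimension of a measure in $\calN$. There are at most $2^kBR$ possible branches at the root, each carrying at most $k$ subtrees. Thus the trees of depth at most $n+1$ have total value at most
\[
\int_\R\Big(1+CR^{-3/2}(1+x^2)(M+1)^k\Big)^{2^kBR}d\rho(x)\leq\int_\R e^{C'(1+x^2)/\sqrt R}\,d\rho(x),
\]
where $C'$ depends only on $\calN$ and $B$. The last integral tends to $M$ as $R\to\infty$, so it is at most $M+1$ once $R$ exceeds a constant depending only on $\calN$ and $B$. This proves the claim. Removing the tree without branches gives \eqref{eq:goal}.
\end{proof}

\section{Every thick surface is close to a balanced map}\label{sec:thick}

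In this section, we apply Theorem~\ref{thm:equations} to random fillings of the faces of a suitable map. We fix the integer $m$ from Proposition~\ref{prop:random}. For an integer $R\geq4$, an \emph{$R$-map} is a map whose faces have between $m$ and $6m$ corners and whose vertices have degrees between $R$ and $3R$.

\subsection{Large faces and large degrees}

\begin{lem}\label{lem:Rmap}
For every $\eps>0$ and $R\geq4$, there are $g_0$ and $D$ such that every $\eps$-thick surface $X$ of genus at least $g_0$ is within distance $D$ of $|\calP|$ for some $R$-map $\calP$.
\end{lem}
\begin{proof}
Let $r\geq\eps$ be a large number, to be chosen in terms of $\eps$ and $R$. If the genus is large, then the diameter of $X$ is at least $r$ by area considerations. Every ball of radius $r/2$ in $X$ then contains $\lfloor r/(2\eps)\rfloor$ disjoint embedded disks of radius $\eps/2$, centered along a minimizing geodesic. Choose $r$ so that these disks have total area at least $3\pi mR$.

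Take a maximal $r$-separated subset of $X$. Its preimage in $\HH$ is $\eps$-separated and $r$-dense. Each Voronoi cell of the preimage is a compact convex polygon whose projection to $X$ contains a ball of radius $r/2$. A hyperbolic $n$-gon has area less than $n\pi$, so each cell has at least $3mR$ sides.

The faces of the dual Delaunay decomposition are convex polygons inscribed in circles of radius at most $r$. Project this decomposition to $X$ and add diagonals to get a triangulation $\T_0$, whose degrees are at least $3mR$. Its triangles have sides at least $\eps$ and circumradius at most $r$, so they belong to a compact family of non-degenerate triangles. Hence the degrees of $\T_0$ are bounded above in terms of $\eps$ and $r$. For the same reason, each triangle can be sent to the corresponding face of $|\T_0|$ by a uniformly bi-Lipschitz map with constant speed on each side. Thus $X$ is within bounded distance of $|\T_0|$.

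We next merge triangles into large faces. Take a spanning tree of the trivalent graph dual to $\T_0$ and root it at a leaf. As long as at least $m$ vertices remain, remove a smallest subtree that consists of a vertex and all its remaining descendants and has at least $m$ vertices. Such a subtree has at most $2m-1$ vertices. Attach whatever is left at the end to the last subtree removed. This partitions the triangles into subtrees with between $m$ and $3m-2$ vertices.

Erasing the edges of $\T_0$ dual to the edges of these subtrees gives a map $\calP_0$ whose faces have between $m$ and $3m$ corners. Each corner of $\calP_0$ is a union of at most $3m$ corners of $\T_0$, so the degrees of $\calP_0$ are at least $R$.

Finally, we split the vertices of large degree, working in the dual map $\calP_0^*$. Consider one of its faces, with $n\geq R$ corners, and let $k=\lfloor n/R\rfloor$. Then $n+2(k-1)$ lies between $kR$ and $3kR$, so it is a sum of $k$ integers between $R$ and $3R$. Cut the face into a row of $k$ polygons of these sizes, using $k-1$ diagonals with no common endpoints. This at most doubles the degrees of the vertices of $\calP_0^*$. The dual of the resulting map is an $R$-map $\calP$, and two applications of Lemma~\ref{lem:subdivide} bound the distance from $|\T_0|$ to $|\calP|$.
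\end{proof}

\subsection{Choosing the marked corners}

Give each corner of a $d$-gon in an $R$-map the \emph{nominal weight} $\mu_d$ from Proposition~\ref{prop:random}. We want to choose two nearly opposite corners at each vertex, in such a way that the faces containing them are sparse. We use the following theorem \cite{Haxell}.

\begin{thm}[Haxell]
Suppose that the vertices of a finite graph with degrees at most $k$, where $k\geq1$, are partitioned into classes of size at least $2k$. Then one can choose a vertex in each class so that no two chosen vertices are adjacent.
\end{thm}

\begin{lem}\label{lem:marks}
Let $R$ be a sufficiently large perfect square. In any $R$-map, one can choose two distinct corners at each vertex so that:
\begin{enumerate}
\item at each vertex, the two sequences of corners between the chosen ones have total nominal weights differing by at most $10$;
\item each face contains at most two chosen corners;
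\item each vertex belongs to at most $2\sqrt R$ faces that contain a chosen corner.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\alpha$ be a corner at a vertex $v$. Go around $v$ counterclockwise, starting just after $\alpha$ and adding nominal weights. Let $\alpha'$ be the corner at which the sum first reaches half of the total at $v$. Call $(\alpha,\alpha')$ a \emph{candidate} at $v$. Since nominal weights lie in $[3,5]$, every candidate satisfies (1), and the map $\alpha\mapsto\alpha'$ is at most two-to-one. So there are at least $R$ candidates at each vertex, and each corner belongs to at most three candidates.

Divide the corners at each vertex into $\sqrt R$ groups of size at most $3\sqrt R$. Say that a candidate $(\alpha,\alpha')$ \emph{touches} a group if the face containing $\alpha$ or the face containing $\alpha'$ has a corner in that group. Declare two candidates adjacent if they touch a common group. A candidate touches at most $12m$ groups, and a group is touched by at most $3\sqrt R\cdot6m\cdot3$ candidates. Thus each candidate has at most $648m^2\sqrt R$ neighbors, which is less than $R/2$ for large $R$.

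By Haxell's theorem, we can choose one candidate at each vertex so that each group is touched by at most one chosen candidate. Two candidates with corners in the same face touch a common group, which gives (2). The corners of a group lie in at most two faces that contain a chosen corner, which gives (3).
\end{proof}

\subsection{Balancing all the vertices}

\begin{prop}\label{prop:balance}
There are universal constants $R$ and $N$ such that every $R$-map $\calP$ has a balanced subdivision with at most $N$ corners in each face of $\calP$.
\end{prop}
\begin{proof}
Let $R$ be a large perfect square and choose corners as in Lemma~\ref{lem:marks}. Call a face \emph{frozen} if it contains a chosen corner, and \emph{free} otherwise.

For each chosen corner, cut a $13$-gon off its face along a diagonal from that corner, and mark the $13$-gon at that corner. If a face has two chosen corners, then one of the two boundary arcs between them has at least $24$ edges since $m\geq48$. In that case, we cut off the first twelve and the last twelve edges of this arc. Triangulate the rest of each frozen face by diagonals.

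Fill the free faces independently, using the random fillings from Proposition~\ref{prop:random}. Only finitely many subdivided polygons can occur, which gives the bound $N$. The new vertices are balanced by the definition of a filling. It remains to show that all the vertices of $\calP$ are balanced with positive probability.

Let $V$ be the set of these vertices. Each $v\in V$ has exactly two marked corners, which separate the other corners at $v$ into two sequences. Give one sequence the sign $+$ and the other the sign $-$. In this way, each corner $\alpha$ of a free face receives a sign $s_\alpha$ that does not depend on the fillings. For a free face $P$ with weight vector $(a_\alpha)$, let $V_P$ be its set of vertices and define
\[
Y_P(v)=\sum_{\alpha\text{ corner of $P$ at }v}s_\alpha a_\alpha\qquad(v\in V_P).
\]
Let $Y=\sum_PY_P$, and let $-c(v)$ be the signed total weight at $v$ coming from the frozen faces. Then $v$ is balanced if and only if $Y(v)=c(v)$.

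We check the hypotheses of Theorem~\ref{thm:equations}. Different coordinates of $Y_P$ involve disjoint sets of corners, so they are uncorrelated. The homomorphism $(a_\alpha)\mapsto Y_P$ is onto $\Z^{V_P}$, so the differences of the values of $Y_P$ generate that group. Hence the law of $Y_P$ is good. It is determined by the number of corners of $P$, their signs, and which of them share a vertex. So it belongs to a finite set $\calN$ that depends only on $m$.

Put $R'=R/(12m)$. If $R$ is large, then the number of free faces containing a given vertex is at least $R/(6m)-2\sqrt R\geq R'$ and at most $3R=36mR'$.

Finally, the expected weight of a corner of a free face is its nominal weight. By Lemma~\ref{lem:marks}, the signed nominal weights of the unchosen corners at $v$ add up to at most $10$ in absolute value. The number $\E Y(v)-c(v)$ differs from this sum only through the frozen faces containing $v$. There are at most $2\sqrt R$ of these, and each contributes an amount bounded in terms of $m$. Thus $\|c-\E Y\|_\infty\leq B\sqrt{R'}$ for some $B\geq36m$ that depends only on $m$.

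Since $\calN$ and $B$ depend neither on $R$ nor on $\calP$, we can fix $R$ so large that $R'\geq R_0$. Theorem~\ref{thm:equations} then gives $\mathbb P(Y=c)>0$.
\end{proof}

We can now prove the second assertion of Theorem~\ref{thmA}.

\begin{thm}\label{thm:thick}
For every $\eps>0$, there is a $D(\eps)$ such that $\dist(X,\A_g)\leq D(\eps)$ for every $g\geq2$ and every $\eps$-thick $X\in\M_g$.
\end{thm}
\begin{proof}
Let $R$ and $N$ be as in Proposition~\ref{prop:balance}, and let $g_0$ be as in Lemma~\ref{lem:Rmap}. If $g\geq g_0$, then $X$ is within bounded distance of $|\calP|$ for some $R$-map $\calP$. Let $\D$ be the balanced subdivision of $\calP$ given by Proposition~\ref{prop:balance}. By Lemma~\ref{lem:subdivide}, $|\calP|$ is within bounded distance of $|\D|$. The degrees of $\D$ are at most $3RN$, so $|\D|$ is within bounded distance of $\A_g$ by Proposition~\ref{prop:balanced}.

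For each of the finitely many $g<g_0$, the $\eps$-thick part of $\M_g$ is compact \cite{Mumford} and $\A_g$ is non-empty by Lemma~\ref{lem:nonempty}.
\end{proof}

\section{Short geodesics are the only obstruction}\label{sec:end}

\subsection{Shortening the collars}

To pass from thick surfaces to all surfaces, we use the following standard estimate (compare \cite{RafiTao}). We include a proof to show that the constants do not depend on the genus.

\begin{lem}\label{lem:thicken}
There are universal constants $\eps_0$ and $C$ such that every closed hyperbolic surface $X$ is within distance $\frac12\log^+(1/\sys(X))+C$ of an $\eps_0$-thick surface.
\end{lem}
\begin{proof}
Fix a small number $\ell_0>0$. By the collar lemma \cite[Chapter 4]{Buser}, each primitive closed geodesic of length $\ell<\ell_0$ has an embedded neighborhood with metric
\[
dr^2+\ell^2\cosh^2(r)\,dt^2,\qquad t\in\R/\Z,\quad\ell\cosh r\leq2,
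\]
and these neighborhoods are disjoint. Let $A_\ell$ be the smaller annulus where $\ell\cosh r\leq1$. The circle in $A_\ell$ at distance $s$ from a boundary component has length
\[
f_\ell(s)=\cosh s-\sqrt{1-\ell^2}\,\sinh s .
\]
If $\ell_0$ is small, then for all $\ell\leq\ell_0$ these functions are $C^2$-close to $e^{-s}$ on $[0,1]$.

Replace each $A_\ell$ by a copy of $A_{\ell_0}$, using a fixed cutoff function to interpolate from $f_\ell$ to $f_{\ell_0}$ on $0\leq s\leq1$ at both ends. For small $\ell_0$, the resulting smooth metric has curvature at most $-1/2$.

This metric has no essential closed curve shorter than $\ell_0$. Indeed, if such a curve met one of the new annuli, then it would stay in the corresponding larger neighborhood, where every circle has length at least $\ell_0$. If it avoided the new annuli, then it would be a curve in $X$ homotopic to a multiple of the core of some $A_\ell$ but disjoint from $A_\ell$. Lifting to the annular cover shows that such a curve has length at least $1$.

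By the Ahlfors--Schwarz lemma, the new metric is at most $\sqrt2$ times the hyperbolic metric in its conformal class. The latter is therefore $\eps_0$-thick with $\eps_0=\ell_0/\sqrt2$.

The modulus of $A_\ell$ lies between $1$ and $\pi/\ell$, and the modulus of its replacement lies between two positive constants. Map one to the other affinely in flat cylindrical coordinates, and use the identity outside the annuli. This map has dilatation at most a constant times $\max(1,1/\sys(X))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The upper bound on $\dist(X,\A_g)$ follows from Lemma~\ref{lem:thicken} and Theorem~\ref{thm:thick} with $\eps=\eps_0$.

For the lower bound, note that $\Delta$ is cocompact, so its hyperbolic elements have translation length at least some $s_0>0$. Hence every $Y\in\A_g$ is $s_0$-thick. By Wolpert's inequality \cite{Wolpert}, a $K$-quasiconformal map multiplies the geodesic length of any homotopy class by at most $K$. Applying this to a systole of $X$ shows that any $K$-quasiconformal map $X\to Y$ has $K\geq\max(1,s_0/\sys(X))$.
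\end{proof}

\subsection{Common covers}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Theorem~\ref{thm:thick}, there are torsion-free subgroups $\Gamma$ and $\Gamma'$ of $\Delta$ and quasiconformal maps $X\to\HH/\Gamma$ and $Y\to\HH/\Gamma'$ of dilatation at most $e^{2D(\eps)}$. The orbifold $\HH/\Delta$ has area $\pi/21$, so these subgroups have indices $84(g-1)$ and $84(h-1)$ in $\Delta$. Therefore $\Gamma\cap\Gamma'$ has index at most $84(h-1)$ in $\Gamma$ and at most $84(g-1)$ in $\Gamma'$.

Pull back the cover $\HH/(\Gamma\cap\Gamma')$ to $X$ and to $Y$. The two maps lift with the same dilatations, and composing one lift with the inverse of the other proves the first statement with $K=e^{4D(\eps)}$. The second statement is the case $Y=S$, with $\eps$ replaced by $\min(\eps,\sys(S))$.
\end{proof}

\end{document}
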